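\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\title{The price of soundness in low-degree tests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how small the error of a $q$-query test for degree-$d$ polynomials
over $\F_2$ can be on functions which are very far from these polynomials.

We show that error $s$ requires $\Omega(2^d d^{-2}\log(1/s))$ queries, even
for adaptive tests and at any fixed distance below $1/2$. Hence independent
repetition of the Gowers norm test is optimal up to a factor $O(d^2)$. The main
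step is a bound, tight up to a constant, on the dimension of a set in which
every point takes part in a parity check of the Reed-Muller code.

We also treat distances tending to $1/2$. For $d=2$ we find the optimal
soundness exactly, for every $q$, which proves a conjecture of Samorodnitsky.
For $d=3$ no test attains the analogous trade-off. For large $d$, every test
assembled from Gowers norm checks still spends $2^{d-o(d)}$ queries per bit of
soundness.
\end{abstract}

\section{Introduction}
This paper is about the number of queries a low-degree test must make in order
to halve its probability of error.

For linear functions the answer is known. The graph tests of Samorodnitsky and
Trevisan \cite{ST00} use each query in many checks, and the checks behave almost
independently on functions far from linear. Almost every query then halves the
error. This phenomenon, known as query recycling, underlies the construction of
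query-efficient PCPs. Samorodnitsky \cite{Sam} extended it to quadratic
polynomials by proving an inverse theorem for the third Gowers norm, and
conjectured that the trade-off of his test is asymptotically optimal.

Inverse theorems are now available in every degree \cite{TZ}, with polynomial
bounds for the third and fourth norms \cite{GGMT,GP}. One might therefore expect
query recycling to work in every degree. Our main results show that its power
is very limited.

Let $\cP_d$ be the space of polynomial functions $\F_2^n\to\F_2$ of degree at
most $d$. A function is {\it $\delta$-far} if it differs from each member of
$\cP_d$ on at least a $\delta$-fraction of the points. Logarithms are to base $2$.

\begin{definition}
A {\it degree-$d$ test} with $q$ queries and completeness $c$ consists, for each
$n$, of a randomized and possibly adaptive algorithm which reads at most $q$
values of $f:\F_2^n\to\F_2$, and accepts each $f\in\cP_d$ with probability at
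least $c$. Its {\it soundness at distance $\delta$} and its {\it limit
soundness} are
$$
s(\delta)=\limsup_{n\to\infty}\ \max_{f\ \delta\text{-far}}\Pr[f\text{ is accepted}],
\qquad s_*=\lim_{\delta\uparrow 1/2}s(\delta).
$$
\end{definition}

Limit soundness is the notion used in \cite{Sam}. For a test with $c=1$ and
soundness $s$, the ratio $q/\log(1/s)$ is its {\it amortized query complexity}.
We prove the following.

\begin{itemize}
\item At any fixed distance, every degree-$d$ test has amortized query
complexity $\Omega(2^d/d^2)$. Plain repetition achieves $O(2^d)$. The lower
bound remains exponential in $d$ at distance $\frac12-2^{-2^{d/2}}$.
\item The best limit soundness of a degree-$2$ test is attained, for every $q$,
by a hypergraph test. This is an exact form of the conjecture in \cite{Sam}.
\item From degree $3$ on, limit soundness behaves differently. No cubicity test
has $s_*\le 2^{-q+O(q^{3/4})}$, which is the trade-off suggested by degrees $1$
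and $2$. Tests made of the standard parity checks have amortized query
complexity at least $4/3$, and at least $\Omega(2^d/d^3)$, as $q\to\infty$.
\end{itemize}

The first result rests on a statement about point sets in $\F_2^n$: if no point
of a set $Q$ can be separated from the others by a polynomial of degree $d$,
then $Q$ lies in an affine subspace of dimension $O(d|Q|/2^d)$.

Two questions are not settled here. We do not close the gap of $d^2$. And for
$d\ge3$ we do not know whether tests with nonstandard parity checks can have
$s_*=2^{-(1-o(1))q}$.

\medskip\noindent{\it Organization}

Section~\ref{sec:two} deals with quadraticity tests, Section~\ref{sec:fixed}
with general degree at a fixed distance, and Section~\ref{sec:limit} with limit
soundness in degree at least $3$. Section~\ref{sec:tools} presents the tools.
All proofs are in the Appendices.

\section{Degree-$2$ Tests}\label{sec:two}
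Let $\Delta$ be a {\it complex} on $[t]$, that is, a family of subsets of $[t]$
closed under taking subsets. It defines the following {\it hypergraph test} of
degree $d$, which has perfect completeness and makes at most $|\Delta|$ queries.

\medskip
\noindent\fbox{\begin{minipage}{5in}
Pick $x,y_1,\dots,y_t\in\F_2^n$ independently and uniformly.\\
Accept if and only if $\sum_{S\subseteq e}f\big(x+\sum_{i\in S}y_i\big)=0$
for every $e\in\Delta$ of size $d+1$.
\end{minipage}}
\medskip

Apart from the random base point $x$, this is the graph test of \cite{ST00} for
$d=1$ and the quadraticity test of \cite{Sam} for $d=2$. A single check has bias
$$
\|f\|_{U_{d+1}}^{2^{d+1}}=\E_{x,y_1,\dots,y_{d+1}}
(-1)^{\sum_{S\subseteq[d+1]}f(x+\sum_{i\in S}y_i)},
$$
and this formula defines the Gowers norm. The inverse theorem of \cite{Sam}
states that for every $\eta>0$ there is $\epsilon>0$ such that functions
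$(\frac12-\epsilon)$-far from $\cP_2$ satisfy $\|f\|_{U_3}\le\eta$.

For $d=1$ the complete graph test is optimal. This was shown by Samorodnitsky
and Trevisan \cite{ST06} for non-adaptive tests, and directly for adaptive tests
by Lovett \cite{Lov}.

\medskip\noindent{\bf Our results}

Let $e_d(q)$ be the largest number of sets of size $d+1$ in a complex with at
most $q$ members. By the Kruskal--Katona theorem, $e_d(q)=\binom t{d+1}$ when
$q=\sum_{i\le d+1}\binom ti$ and $t\ge d+1$. Since $q-e_d(q)$ is nondecreasing,
$e_d(q)=q-\Theta_d(q^{d/(d+1)})$.

\begin{theorem}\label{thm:exact}
Let $d\ge1$. Every degree-$d$ test with $q$ queries and completeness $c$ has
$s_*\ge c\,2^{-e_d(q)}$. There is a hypergraph test with at most $q$ queries
which accepts each $f$ with probability at most $2^{-e_d(q)}+\|f\|_{U_{d+1}}$.
\end{theorem}

The lower bound is a short extension of Lovett's method, and the upper bound is
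the Cauchy--Schwarz argument of \cite{Sam,ST06}. Together with the inverse
theorem they give the conjecture.

\begin{corollary}
The least limit soundness of a quadraticity test with $q$ queries and perfect
completeness is exactly
$$2^{-e_2(q)}=2^{-q+(\frac12+o(1))(6q)^{2/3}}.$$
In particular, the test given by the complete $3$-uniform hypergraph is optimal
among all tests with the same number of queries.
\end{corollary}

\section{Reed-Muller Codes of Higher Order}\label{sec:fixed}
The space $\cP_d$ is the Reed-Muller code of order $d$. Its standard parity
check \cite{AKKLR} sums $f$ over a $(d+1)$-dimensional affine subspace, which we
call a {\it flat}. Bhattacharyya, Kopparty, Schoenebeck, Sudan and Zuckerman
\cite{BKSSZ} proved that a random flat rejects a $\delta$-far function with
probability at least $\min\{2^d\delta,\epsilon_1\}$, where $\epsilon_1>0$ is an
absolute constant. So $O(2^d\log(1/s))$ queries give soundness $s$ at every
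distance $\delta\ge 2^{-d}$.

In the other direction, a test needs $2^{d+1}$ queries to see any parity check
\cite{AKKLR}, and $\log(1/s)$ queries to reject a random function. These bounds
allow a test with $O(2^d+\log(1/s))$ queries, in which the exponential cost is
paid only once. There is room for such a test: a subspace of dimension $2d+1$
has half as many independent checks as it has points.

\medskip\noindent{\bf Our results}

Our main theorem says that the exponential cost is paid for every bit of
soundness.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $0<\epsilon<1/2$. Every degree-$d$ test with $q$ queries and
completeness $c>0$ satisfies
$$
q\ \ge\ \frac{2^d}{48\,d\,(d+\log(1/\epsilon))}\cdot
\log\frac{c}{s(\frac12-\epsilon)}.
$$
\end{theorem}

\begin{corollary}
Let $d\ge2$, $2^{-d}\le\delta\le1/4$ and $0<s\le1/2$. The least number of
queries of a degree-$d$ test with perfect completeness and $s(\delta)\le s$
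lies between $\Omega(2^dd^{-2}\log(1/s))$ and $O(2^d\log(1/s))$.
\end{corollary}

\noindent{\bf Discussion}

Theorems~\ref{thm:exact} and \ref{thm:main} are consistent because of the
additive term $\|f\|_{U_{d+1}}$. The function which fools the test in
Theorem~\ref{thm:main} depends on $O(d+\log(1/\epsilon))$ linear forms. It is far
from $\cP_d$, but its Gowers norm is close to $1$ whenever the theorem is
informative.

\section{Limit Soundness in Degree Three and Higher}\label{sec:limit}
Theorem~\ref{thm:main} gives nothing when $\epsilon\to0$ with $d$ fixed. In this
regime the bound of Theorem~\ref{thm:exact} would be attained if far functions
had small Gowers norm. Lovett, Meshulam and Samorodnitsky \cite{LMS} and Green
and Tao \cite{GT} showed that this fails for $d=3$: the elementary symmetric
polynomial of degree $4$ is far from cubics and has large $U_4$ norm. This
defeats the usual analysis of hypergraph tests. It does not by itself exclude
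other tests with the same parameters.

\medskip\noindent{\bf Our results}

\begin{theorem}\label{thm:cubic}
Let $d\ge3$ and let $d+1$ be a power of $2$. Every degree-$d$ test with $q$
queries and completeness $c$ has
$$
s_*\ge\frac c2\cdot2^{-q+h},\qquad\text{where }
h=\frac{q^{1-1/(2d)}}{8d(d+1)}.
$$
\end{theorem}

For cubics, $h$ has order $q^{5/6}$, while $q-e_3(q)$ has order $q^{3/4}$.

We can say much more about tests made of standard checks. A {\it flat test}
draws a family of flats from an arbitrary distribution, queries their union, and
accepts if and only if $f$ sums to zero on each of them. One example is the test
which checks that $f$ has degree at most $d$ on a random subspace of a given
dimension. Hypergraph tests are also flat tests, once we condition on the
$y_i$ being linearly independent, which does not affect soundness.

\begin{theorem}\label{thm:flat}
Let $d\ge3$. Every flat test of degree $d$ with $q$ queries has
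$s_*\ge\frac12\,2^{-\gamma_dq}$, where
$$
\gamma_d=\min\Big\{\frac34,\ \frac{3}{2^{d+1}}\sum_{i\le3}\binom{d+1}i\Big\}.
$$
\end{theorem}

Thus flat tests achieve $s_*=2^{-(1-o(1))q}$ if and only if $d\le2$.

\section{Tools}\label{sec:tools}
For $Q\subseteq\F_2^n$ let $\cP_j(Q)$ be the space of restrictions of members of
$\cP_j$ to $Q$, and let $h_j(Q)$ be its dimension. For nonempty $Q$, the affine
span of $Q$ has dimension $h_1(Q)-1$.

\subsection{Redundant sets}
\begin{definition}
A point $x\in Q$ is {\it $d$-isolated} if $\cP_d(Q)$ contains the indicator of
$x$. The set $Q$ is {\it $d$-redundant} if it has no $d$-isolated points.
\end{definition}

An isolated point takes part in no parity check, so a test learns nothing from it.

\begin{theorem}\label{thm:dim}
If $d\ge2$ and $Q$ is $d$-redundant, then $h_1(Q)\le 8(d-1)|Q|/2^d$.
\end{theorem}

\begin{example}
A union of $N$ flats in general position is $d$-redundant. It has $N2^{d+1}$
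points and $h_1=N(d+2)$. So the theorem is tight within a factor of $16$ for
arbitrarily large sets.
\end{example}

In the language of \cite{Sam}, suppose that a binary matrix with $T$ distinct
columns defines a generalized average which equals $1$ on all polynomials of
degree $d$. Then its rank is $O(dT/2^d)$, and the matrix of the Gowers norm is
extremal up to a constant.

A bound of the same order follows from Ward's theorem \cite{Ward} under the
stronger assumption that all weights in the code $\cP_1(Q)$ are divisible by
$2^d$. Our proof uses the independent flats of Nelson and Norin \cite{NN}.

\subsection{Masking by a random polynomial}
The next lemma removes adaptivity. The idea appears in \cite{BHR,Lov}.

\begin{lemma}\label{lem:mask}
Suppose that for each $n$ there is a random function $g$ on $\F_2^n$ which is
$\delta$-far with probability $1-o(1)$, and satisfies
$\Pr[g|_Q\in\cP_d(Q)]\ge\pi$ for all $Q$ of size at most $q$. Then every
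degree-$d$ test with $q$ queries and completeness $c$ has $s(\delta)\ge c\pi$.
\end{lemma}

\subsection{Digits of the Hamming weight}
Define $k$ by $2^{k-1}\le d<2^k$. Take independent uniformly random affine
functions $\ell_1,\dots,\ell_m$ on $\F_2^n$, and set
$$
u(x)=\#\{i:\ell_i(x)=1\},\qquad g_m(x)=\binom{u(x)}{2^k}\bmod2 .
$$
Then $g_m$ is the elementary symmetric polynomial of degree $2^k$ in the
$\ell_i$. By Lucas' theorem it is also the binary digit of $u$ in position $k$.
The following is a consequence of an argument of Alon and Beigel \cite{AB}, used
for the same purpose in \cite{GT}.

\begin{lemma}\label{lem:far}
For every $\delta<1/2$ and all sufficiently large $m$, the function $g_m$ is
$\delta$-far with probability tending to $1$ as $n\to\infty$.
\end{lemma}

We will also use the standard fact that a random walk on a finite abelian group
converges to the uniform distribution if its steps generate the group and
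include $0$. Our walks are determined by the code $\cP_1(Q)$. There are finitely
many such codes with $|Q|\le q$, so the convergence is uniform in $Q$ and $n$.

\section{Appendix A: Proofs of Theorems~\ref{thm:dim} and \ref{thm:main}}
Let $M$ be a finite set of nonzero vectors over $\F_2$. Call $J\subseteq M$
{\it free} if it is linearly independent and $\mathrm{span}(J)\cap M=J$. The first
lemma is a weak form of the theorem of Nelson and Norin \cite{NN}. We include
the contraction argument for completeness.

\begin{lemma}\label{lem:nn}
If all free subsets of $M$ have size at most $T$, then
$\mathrm{rank}(M)\le\sum_{i\ge0}\min\{T,|M|/2^i\}$.
\end{lemma}

\begin{proof}
We use induction on $|M|$, the empty set being trivial. Take an
inclusion-maximal free set $J$. Let $M'$ be the image of $M\setminus J$ in the
quotient by $\mathrm{span}(J)$. It consists of nonzero vectors, and
$\mathrm{rank}(M)=|J|+\mathrm{rank}(M')$.

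If some $x\in M\setminus J$ were the only point of $M$ in $x+\mathrm{span}(J)$,
then $J\cup\{x\}$ would be free. So every point of $M'$ has at least two
preimages, and $|M'|\le|M|/2$.

Let $J'$ be free in $M'$, and form $I\subseteq M$ by choosing one preimage of
each of its points. Then $I$ is independent, and the quotient map is injective on
$\mathrm{span}(I)$. Any $y\in\mathrm{span}(I)\cap M$ has a nonzero image, which
lies in $\mathrm{span}(J')\cap M'=J'$. By injectivity $y\in I$. So $I$ is free and
$|J'|\le T$. The lemma follows from the induction hypothesis for $M'$ and from
$|J|\le\min\{T,|M|\}$.
\end{proof}

We identify $Q\subseteq\F_2^n$ with $\{(1,x):x\in Q\}$. A free subset of $Q$ is
then an affinely independent set whose affine span contains no other point of $Q$.

\begin{lemma}\label{lem:free}
If $d\ge2$ and $Q$ is $d$-redundant, every free $J\subseteq Q$ has
$|J|\le8|Q|/2^d$.
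\end{lemma}

\begin{proof}
Choose $\ell_1,\dots,\ell_{d-2}$ independently and uniformly among the affine
functions which equal $1$ on $J$. A point of $Q\setminus J$ lies outside the
affine span of $J$, so the values of the $\ell_i$ at this point are independent
uniform bits. We may therefore fix the $\ell_i$ so that the set
$$R=\{y\in Q\setminus J:\ \ell_1(y)=\dots=\ell_{d-2}(y)=1\}$$
has at most $4|Q|/2^d$ points. We claim that $|J|\le2|R|$.

Suppose not. Let $D\subseteq\F_2^J$ consist of the restrictions to $J$ of the
affine functions vanishing on $R$. Since $J$ is affinely independent,
$\dim D\ge|J|-|R|>|J|/2$. Choose an information set $I\subseteq J$ of $D$, that
is, a set for which restriction $D\to\F_2^I$ is a bijection.

As $\dim D>|J\setminus I|$, some nonzero word of $D$ vanishes on $J\setminus I$.
Let $x\in I$ be a point of its support. There is also a word of $D$ whose
restriction to $I$ is the indicator of $x$. Extend these two words to affine
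functions $\lambda,\lambda'$ vanishing on $R$. Then $\lambda\lambda'$ is the
indicator of $x$ on $J\cup R$, and $\lambda\lambda'\ell_1\cdots\ell_{d-2}$ is the
indicator of $x$ on $Q$. So $x$ is $d$-isolated, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Apply Lemma~\ref{lem:nn} with $T=8|Q|/2^d$. The $d-2$ terms with $i\le d-3$
contribute $T$ each, and the remaining terms sum to $T$. Hence
$h_1(Q)\le(d-1)T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m=\lceil3d+6\log(1/\epsilon)\rceil$. The polynomials of degree at most $d$
on $\F_2^m$ form a space of dimension
$$
\sum_{i\le d}\binom mi\le2^d(3/2)^m\le 2^{d-m/3}\,2^m\le\epsilon^22^m .
$$
By Hoeffding's inequality, a random function on $\F_2^m$ is within distance
$\frac12-\epsilon$ of a given one with probability at most
$\exp(-2\epsilon^22^m)$. By the union bound there is a
$(\frac12-\epsilon)$-far function $g_0$ on $\F_2^m$.

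Let $g=g_0\circ L$, where $L:\F_2^n\to\F_2^m$ is a uniformly random affine map.
With probability $1-o(1)$ the map $L$ is onto. In that case $\F_2^n$ is a
disjoint union of affine subspaces which $L$ maps bijectively onto $\F_2^m$, and
so $g$ is $(\frac12-\epsilon)$-far.

Let $|Q|\le q$, and obtain $Q^\circ$ by deleting the $d$-isolated points of $Q$.
The space $\cP_d(Q)$ contains all functions supported on $Q\setminus Q^\circ$.
Hence a function on $Q$ lies in $\cP_d(Q)$ if and only if its restriction to
$Q^\circ$ lies in $\cP_d(Q^\circ)$. In particular $Q^\circ$ is $d$-redundant.

The map $L$ vanishes on $Q^\circ$ with probability $2^{-mh_1(Q^\circ)}$. When
this happens $g$ is constant on $Q^\circ$, and so $g|_Q\in\cP_d(Q)$. By
Theorem~\ref{thm:dim} and Lemma~\ref{lem:mask},
$$
s(\tfrac12-\epsilon)\ge c\cdot2^{-8(d-1)mq/2^d}.
$$
It remains to note that $m\le6(d+\log(1/\epsilon))$.
\end{proof}

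\section{Appendix B: Proofs of Theorems~\ref{thm:cubic} and \ref{thm:flat}}
\subsection{Proof of Theorem~\ref{thm:cubic}}
We begin with a lemma on graded algebras. It will show that when a query set has
many checks, most of them involve only a few linear forms. The proof combines a
minimal growth argument in the style of Petridis \cite{Pet} with an observation
of Flanders \cite{Fla}. A product of subspaces means the span of the products of
their elements.

\begin{lemma}\label{lem:graded}
Let $A=\bigoplus A_i$ be a finite-dimensional commutative graded algebra over
$\F_2$, and let $K\ge d\ge2$. There are subspaces $I_i\subseteq A_i$, for
$1\le i\le d+1$, such that $I_iA_1\subseteq I_{i+1}$ for $i\le d$, and
$$
\dim I_{d+1}\le K\dim A_d,\qquad
\dim(A_1/I_1)\le\frac{\dim A_d}{(K-1)(K-2)\cdots(K-d+1)} .
$$
\end{lemma}

\begin{proof}
Extend scalars to the algebraic closure. The function
$\Phi(Z)=\dim(ZA_1)-K\dim Z$ on subspaces of $A_d$ satisfies
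$\Phi(Z+Z')+\Phi(Z\cap Z')\le\Phi(Z)+\Phi(Z')$. So it has a unique largest
minimizer $I_d$. This subspace is Galois invariant, and hence is defined over
$\F_2$. The same is then true of
$$
I_{d+1}=I_dA_1,\qquad I_i=\{x\in A_i:xA_1\subseteq I_{i+1}\}\quad(i<d).
$$
The first bound follows from $\Phi(I_d)\le\Phi(0)=0$.

Put $B_i=A_i/I_i$. Multiplication by an element of $A_1$ maps $B_i$ to
$B_{i+1}$. We show by downward induction on $i\le d$ that
\begin{equation}\label{eq:exp}
\dim(UA_1)\ge(K-d+i)\dim U\quad\text{for every subspace }U\subseteq B_i .
\end{equation}
For $i=d$ this is the minimality of $\Phi(I_d)$. For $i<d$ choose a nonzero
$U\subseteq B_i$ minimizing $\lambda=\dim(UA_1)/\dim U$. By the definition of
$I_i$ we have $\lambda>0$. Choose $\ell\in A_1$ maximizing $\rho=\dim(\ell U)$,
and let $N\subseteq U$ be the kernel of multiplication by $\ell$.

We have $NA_1\subseteq\ell U$. Indeed, suppose that $vx\notin\ell U$ for some
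$x\in N$ and $v\in A_1$, and let $\ell x_1,\dots,\ell x_\rho$ be a basis of
$\ell U$, with $x_j\in U$. For all but finitely many scalars $\tau$, the vectors
$(\ell+\tau v)x_j$ together with $(\ell+\tau v)x=\tau vx$ are independent. This
contradicts the choice of $\ell$.

The minimality of $\lambda$ now gives $\lambda(\dim U-\rho)\le\rho$, that is,
$\rho\ge\lambda\dim U/(1+\lambda)$. Applying the induction hypothesis to $\ell U$,
$$
(K-d+i+1)\rho\le\dim(\ell UA_1)\le\dim(UA_1)=\lambda\dim U .
$$
So $1+\lambda\ge K-d+i+1$, which proves \eqref{eq:exp}. Taking $U=B_i$ for
$i=1,\dots,d-1$ gives the second bound.
\end{proof}

Fix $Q$ with $|Q|\le q$. Let $A_i=\cP_i(Q)/\cP_{i-1}(Q)$, with $\cP_{-1}=0$.
Pointwise multiplication makes $\bigoplus A_i$ a graded algebra of dimension
$|Q|$, in which $w^2=0$ for all $w\in A_1$. A polynomial of degree at most $d+1$
restricts to a member of $\cP_d(Q)$ exactly when its class in $A_{d+1}$ is zero.
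There are two cases.

\medskip\noindent{\it Case 1: $\dim A_d>h$.} Then $\dim A_{d+1}\le q-h$. A uniformly
random member of $\cP_{d+1}$ has zero class with probability at least $2^{-q+h}$.

\medskip\noindent{\it Case 2: $\dim A_d\le h$.} Apply Lemma~\ref{lem:graded} with
$K=2d\,q^{1/(2d)}$, and put $b=\dim(A_1/I_1)$. Each factor $K-j$ in the lemma is
at least $q^{1/(2d)}$, so
$$
(d+1)\dim I_{d+1}\le q/4,\qquad b\le hq^{-(d-1)/(2d)}\le\sqrt q/2 .
$$
Choose a basis $w_1,\dots,w_a$ of $A_1$ such that $w_{b+1},\dots,w_a$ span $I_1$.

Consider $g_m$, which has degree at most $2^k=d+1$. Let $V$ be the $a\times m$
matrix whose $i$-th column holds the coordinates of the class of $\ell_i$. Its
entries are independent uniform bits. Put $G=VV^{t}$. Over $\F_2$ we have
$\mathrm{per}=\det=\det^2$. So, by the Cauchy--Binet formula, the class of $g_m$ is
\begin{equation}\label{eq:class}
\sum_{|S|=d+1}\ \sum_{|T|=d+1}\det(V_{S,T})\prod_{j\in S}w_j
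=\sum_{|S|=d+1}\det(G_{S,S})\prod_{j\in S}w_j .
\end{equation}
(Related formulas appear in \cite{LMS,BKSSZ}.) The matrices $vv^t$ span the
symmetric $a\times a$ matrices. Hence $G$ tends in distribution to a uniform
symmetric matrix as $m\to\infty$.

A uniform symmetric $G$ has zero upper left $b\times b$ block with probability
$2^{-b(b+1)/2}\ge2^{-q/4}$. Condition on this event. The terms of
\eqref{eq:class} with $S\subseteq[b]$ vanish, and all other terms lie in
$I_{d+1}$. Let $p_1,p_2,\dots$ be the coordinates of \eqref{eq:class} in a basis
of $I_{d+1}$. They are polynomials of degree at most $d+1$ in the remaining
entries of $G$, and they vanish at $G=0$. So $\prod_j(1+p_j)$ is a nonzero
function of degree at most $q/4$. By the minimum distance of Reed-Muller codes it
equals $1$ with probability at least $2^{-q/4}$.

Thus $g_m$ has zero class with probability at least $2^{-q/2}-o_m(1)$. For large
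$m$ this exceeds $2^{-q+h}$.

\medskip
Given $\delta<1/2$, take $m$ large. Let $g$ be, with probability $1/2$ each,
either $g_m$ or a uniformly random member of $\cP_{d+1}$. Both are $\delta$-far
with probability $1-o(1)$, by Lemma~\ref{lem:far} and by
Section~\ref{sec:exact}. Lemma~\ref{lem:mask} with $\pi=\frac12\,2^{-q+h}$ completes
the proof. \qed

\subsection{Proof of Theorem~\ref{thm:flat}}
Fix a family of flats with union $Q$, where $|Q|\le q$. Let $L_j$ be the space of
functions on $Q$ which have degree at most $j$ on every flat of the family. The
test accepts $f$ if and only if $f|_Q\in L_d$. Put
$$
\lambda=\dim L_3,\qquad \rho=2^{-d-1}\sum_{i\le3}\binom{d+1}i .
$$

\noindent{\it Step 1: $\lambda\le\rho q$.} Let $F$ be a flat, let $N\subseteq F$,
and let $I$ be an information set of $\cP_3(F)$, so that $|I|=\rho|F|$. The members
of $\cP_3(F)$ supported in $N$ form a space of dimension at most $|N\cap I|$. Every
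translate of $I$ within $F$ is also an information set. Averaging over the
translates bounds this dimension by $\rho|N|$.

Now add the flats one at a time. A flat which brings a set $N$ of new points
raises $\dim L_3$ by at most $\rho|N|$. Summing gives the claim.

\medskip\noindent{\it Step 2: $u\equiv0\pmod8$ on $Q$ with probability at least
$2^{-3\lambda}-o_m(1)$.} View affine functions as integer functions with values
$0$ and $1$, and identify a flat with $\{0,1\}^{d+1}$. On this flat an affine
function has the form $\frac12\big(1\pm\prod_{i\in T}(1-2x_i)\big)$. So any integer
combination $v$ of affine functions has a multilinear expansion
\begin{equation}\label{eq:div}
v=\sum_Sa_S\prod_{i\in S}x_i,\qquad a_S\in\Z,\qquad
2^{|S|-1}\mid a_S\ \text{ for }S\ne\emptyset .
\end{equation}
If all values of $v$ are divisible by $2^{j-1}$, then so are all the $a_S$, by
M\"obius inversion. By \eqref{eq:div}, the function $v/2^{j-1}\bmod2$ then has
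degree at most $j$ on the flat.

Let $H\subseteq(\Z/8\Z)^Q$ be the group generated by the affine functions. Let
$H_j$ consist of its elements all of whose values are divisible by $2^{j-1}$. We
have just seen that $H_j/H_{j+1}$ embeds in $L_j\subseteq L_3$ for $j=1,2,3$.
Therefore $|H|\le2^{3\lambda}$. The claim follows, since $u|_Q\bmod8$ is the
position of a random walk on $H$ after $m$ steps.

\medskip\noindent{\it Step 3: if $u\equiv0\pmod8$ on $Q$, then $g_m$ is accepted.}
If $k=2$, then $g_m$ vanishes on $Q$. Let $k\ge3$ and fix a flat of the family. By
\eqref{eq:div}, on this flat $u/8=\sum_Sb_Sx_S$, where $x_S=\prod_{i\in S}x_i$ and
$b_S$ is an integer divisible by $n_S=2^{\max\{0,|S|-4\}}$. In the ring of power
series over $\F_2$,
$$
(1+z)^{u/8}=\prod_S\Big(1+x_S\big((1+z)^{b_S}-1\big)\Big).
$$
The series $(1+z)^{b_S}-1$ is divisible by $z^{n_S}$, and $|S|\le4n_S$. So the
coefficient of $z^j$ in the product has degree at most $4j$ in $x$. By Lucas'
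theorem, $g_m$ is the coefficient of $z^{2^{k-3}}$. Hence its degree on the flat is
at most $2^{k-1}\le d$.

\medskip
A uniformly random function is accepted with probability
$2^{\dim L_d-|Q|}\ge2^{-(q-\lambda)}$, and by Step 1,
$$\min\{3\lambda,\ q-\lambda\}\le\min\{3\rho q,\ 3q/4\}=\gamma_dq .$$
So an equal mixture of $g_m$ and a uniformly random function passes every family
with probability at least $\frac12\,2^{-\gamma_dq}-o_m(1)$. For each $\delta<1/2$
and all large $m$, this mixture is $\delta$-far with probability tending to $1$ as
$n\to\infty$. Let $n\to\infty$, and then $m\to\infty$. \qed

\section{Appendix C: Other proofs}
\subsection{Proof of Lemma~\ref{lem:mask}}
Let $P$ be uniform in $\cP_d$ and independent of $g$. Fix the random choices of
the test, so that it becomes a decision tree. A leaf which $P$ can reach is
described by a set $Q$ of queries and a vector $a\in\cP_d(Q)$ of answers, and $P$
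reaches it with probability $2^{-h_d(Q)}$. The function $g+P$ reaches the same
leaf with probability
$$
\Pr[g|_Q\in\cP_d(Q)]\cdot2^{-h_d(Q)}\ge\pi\,2^{-h_d(Q)} .
$$
Summing over accepting leaves and averaging over trees, we find that $g+P$ is
accepted with probability at least $c\pi$. It is $\delta$-far whenever $g$ is.
So some $\delta$-far function is accepted with probability at least
$c\pi-o(1)$. \qed

\subsection{Proof of Theorem~\ref{thm:exact}}\label{sec:exact}
Let $g$ be uniform in $\cP_{d+1}$. Its sum over a flat is a uniform bit. So
$\E\|g\|_{U_{d+1}}^{2^{d+1}}$ is the probability that $d+1$ random vectors are
dependent, which is at most $2^{d+1-n}$. For every $P\in\cP_d$, monotonicity of the
Gowers norms gives $|\E(-1)^{g+P}|\le\|g+P\|_{U_{d+1}}=\|g\|_{U_{d+1}}$. Hence, for
each $\delta<1/2$, the function $g$ is $\delta$-far with probability $1-o(1)$.

For any $Q$ we have $\Pr[g|_Q\in\cP_d(Q)]=2^{-(h_{d+1}(Q)-h_d(Q))}$. Order the
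multilinear monomials $x_S$ first by degree and then lexicographically. Let
$\Delta$ consist of the sets $S$ for which $x_S|_Q$ is not a linear combination of
earlier monomials. Then $|\Delta|=|Q|$, and exactly $h_{d+1}(Q)-h_d(Q)$ members of
$\Delta$ have size $d+1$.

If $S\notin\Delta$ and $i\notin S$, multiplying the expression for $x_S$ by $x_i$
shows that $S\cup\{i\}\notin\Delta$. So $\Delta$ is a complex, and
$h_{d+1}(Q)-h_d(Q)\le e_d(q)$ whenever $|Q|\le q$. Lemma~\ref{lem:mask} gives the
lower bound.

For the upper bound, take a complex with at most $q$ members whose family $E$ of
$(d+1)$-sets has size $e_d(q)$. Write $F=(-1)^f$. The acceptance probability is
$$
2^{-|E|}\sum_{E'\subseteq E}\E_{x,y}\prod_{e\in E'}\prod_{S\subseteq e}
F\Big(x+\sum_{i\in S}y_i\Big).
$$
The term with $E'=\emptyset$ is $1$. For any other term pick $e\in E'$, and fix $x$
and all $y_i$ with $i\notin e$. The factor $F(x+\sum_{i\in e}y_i)$ occurs once. Each
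other factor is bounded by $1$ and does not depend on some $y_i$ with $i\in e$.
Applying the Cauchy--Schwarz inequality once for each $i\in e$ removes these
factors, and bounds the term by $\|f\|_{U_{d+1}}$. \qed

\subsection{Proof of Lemma~\ref{lem:far}}
The map $(\ell_1,\dots,\ell_m)$ is onto with probability $1-o(1)$. As in the proof
of Theorem~\ref{thm:main}, it suffices to show that
$\sigma(y)=\binom{|y|}{2^k}\bmod 2$ has correlation $o_m(1)$ with every polynomial $P$
of degree at most $d$ on $\F_2^m$.

Suppose that on some subcube $P$ is a symmetric polynomial of degree at most $d$
plus a polynomial $P'$ of degree at most $j$. By Ramsey's theorem there is a large
set of free variables on which all coefficients of $P'$ of degree $j$ are equal.
After the other variables are fixed in any way, $P$ is a symmetric polynomial plus
a polynomial of degree at most $j-1$. Do this for $j=d,\dots,1$. We obtain a
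partition of $\F_2^m$ into subcubes of dimension $w$, with $w\to\infty$ as
$m\to\infty$, on each of which $P$ is symmetric.

On such a subcube, $(-1)^{\sigma+P}=\varphi(X)$, where $X$ is the Hamming weight of
the free variables. Since $d<2^k$, Lucas' theorem gives
$\varphi(j+2^k)=-\varphi(j)$. So $|\E\varphi(X)|$ is at most the total variation
distance between the binomial variable $X$ and $X+2^k$. This distance tends to $0$
as $w\to\infty$. \qed

\end{document}
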